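\documentclass{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\DeclareMathOperator{\PGL}{PGL} \DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL} \DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\End}{End} \DeclareMathOperator{\Sym}{Sym}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}

\title{Shifted convolution sums with twists of large modulus}
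\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{shifted convolution sums, Hecke eigenvalues, smooth moduli, van der Corput method, trace functions}
\subjclass[2020]{Primary 11F30, 11L07; Secondary 11F70, 11T23}

\begin{abstract}
Let $\lambda_{\pi_1}(n)$, $\lambda_{\pi_2}(n)$ be the Hecke eigenvalues of two cusp forms of level one, and let $K$ be a product of arbitrary periodic functions bounded by $1$, whose periods are small, pairwise coprime, and have product $q$. For every $h\neq 0$ a power saving is obtained in the smoothed sum
\[\sum_{n\asymp X}\lambda_{\pi_1}(n+h)\lambda_{\pi_2}(n)K(n)\]
throughout the range $q\leq X^{1-\eta}$. Spectral estimates stop at $q=X^{1/2}$. As an application, $\sum_{n\leq N}\lambda_\pi(n)K(n)$ has a power saving for $N\geq q^{1/2+\eps}$. This covers all trace functions to smooth squarefree moduli, and for characters it reaches the fourth root of the conductor. The shift $h=0$ is treated when one factor of $K$ is a suitable trace function.
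\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Put $G=\PGL_2(\RR)$ and $\Gamma=\PGL_2(\ZZ)$. A cuspidal automorphic representation $\pi$ of $\Gamma\backslash G$ comes from a holomorphic or Maass eigenform, whose normalized Hecke eigenvalues $\lambda_\pi(n)$ are real. By a \emph{weight} we mean a smooth function $W:\RR^\times\to\CC$ supported in $[1,2]$, and we write
\[\|W\|:=\max_{0\leq j\leq 8}\ \sup_u|W^{(j)}(u)|.\]
We call a function $K:\ZZ\to\CC$ \emph{$y$-split of modulus $q$} if
\[K=K_1\cdots K_r,\qquad q=q_1\cdots q_r,\]
where the integers $q_i\leq y$ are pairwise coprime, $K_i$ has period $q_i$, and $|K_i|\leq 1$. Nothing else is required of the factors, and $r$ is unrestricted.

Our subject is the twisted shifted convolution sum
\begin{equation}\label{Ddef}
D_h(K):=\sum_{m-n=h}\frac{\lambda_{\pi_1}(m)\lambda_{\pi_2}(n)}{\sqrt{mn}}\,K(n)\,W_1\left(\frac mX\right)W_2\left(\frac nX\right),
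\end{equation}
which is trivially $O(1)$. We show that it has cancellation even when the modulus is almost as large as the length of the sum.

\begin{theorem}\label{theorem1}
For every $0<\eta<1$ there is a $\delta>0$ with the following property. Let $\pi_1$, $\pi_2$ be cuspidal automorphic representations of $\Gamma\backslash G$, let $W_1$, $W_2$ be weights, and let $X\geq 1$. If $K$ is $X^{\eta/4}$-split of modulus $q\leq X^{1-\eta}$, then, uniformly in all integers $h\neq 0$,
\[D_h(K)\ll_{\eta,\pi_1,\pi_2}\|W_1\|\,\|W_2\|\,X^{-\delta}.\]
\end{theorem}

\begin{remark}
Any $\delta<2^{-8/\eta}\eta/40$ is admissible. The proof uses no bound towards the conjectures of Ramanujan and Selberg.
\end{remark}

Since the factors $K_i$ are arbitrary, the class of split functions is stable under differencing. One such step doubles the exponent of the admissible modulus for a single cusp form. We write $e(x):=e^{2\pi ix}$.

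\begin{theorem}\label{theorem2}
For every $0<\eta<1$ there is a $\delta>0$ with the following property. Let $\pi$ be a cuspidal automorphic representation of $\Gamma\backslash G$, and let $N\geq 1$. If $K$ is $N^{\eta/20}$-split of modulus $q\leq N^{2-\eta}$, then, uniformly in $\beta\in\RR$,
\[\sum_{n\leq N}\lambda_\pi(n)K(n)e(\beta n)\ll_{\eta,\pi}N^{1-\delta}.\]
\end{theorem}

For example, let $0<\eps<1/2$, let $q$ be squarefree with no prime factor above $q^{\eps/20}$, and let $\Kl_k(n;q)$ be the normalized hyper-Kloosterman sum. By twisted multiplicativity and Deligne's bound, $k^{-\omega(q)}\Kl_k(an;q)$ is $q^{\eps/20}$-split. Hence for some $\delta=\delta(\eps)>0$ we have
\begin{equation}\label{example}
\sum_{n\leq N}\lambda_\pi(n)\Kl_k(an;q)\ll_{\eps,k,\pi}N^{1-\delta},\qquad N\geq q^{1/2+\eps},\quad (a,q)=1.
\end{equation}
The same holds for any product over $p\mid q$ of trace functions of bounded rank, in particular for Dirichlet characters $\chi$. Note that $q^{1/2}$ is the fourth root of the conductor of $\pi\otimes\chi$, so this is the analogue of the range in Burgess's theorem.

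For $h=0$ some hypothesis on $K$ is needed, as $K=1$ and $\pi_1=\pi_2$ show. It suffices to impose one on a single factor. We use the terminology of \cite{FKM}.

\begin{theorem}\label{theorem3}
For every $0<\eta<1$ there is a $\delta>0$ with the following property. Let $\pi_{1,2}$, $W_{1,2}$, $X$ be as in Theorem~\ref{theorem1}, and let $p\leq X^{\eta/4}$ be a prime. Assume that

$\bullet$ $K_0$ is the trace function of a middle extension sheaf $\cK$ on $\mathbb{A}^1_{\FF_p}$ of conductor at most $B$, which is pure of weight $0$, is geometrically irreducible and geometrically nontrivial, and has all its slopes at $\infty$ less than $1$;

$\bullet$ $K'$ is $X^{\eta/4}$-split of modulus $q'$, where $p\nmid q'$ and $pq'\leq X^{1-\eta}$.

\noindent Then for every $\eps>0$ we have
\[D_0(K_0K')\ll_{\eps,\eta,B,\pi_1,\pi_2}\|W_1\|\,\|W_2\|\,X^\eps p^{-\delta}.\]
\end{theorem}

Nonprincipal characters, $e(\bar n/p)$, and $\Kl_k(n;p)$ with $k\geq 2$ are admissible choices of $K_0$. Thus for smooth squarefree $q$ with a prime factor exceeding a small power of $X$, twisted Rankin--Selberg coefficients cancel from length $X=q^{1+\eps}$. For characters this is again the fourth root of the conductor.

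\begin{remark}
The gain in these theorems lies in the range and the generality of the twist. The exponent $\delta$ is very small, and we obtain nothing new for a large prime modulus. The method ends at $q=X$ and $q=N^2$, respectively. By Voronoi summation, extending \eqref{example} for $k=2$ beyond that point is what one needs to pass the exponent of distribution $2/3$ for $\lambda_\pi(n)$ in arithmetic progressions. Nor do we reach a power saving for $\GL_3\times\GL_3$ sums with a fixed shift, perhaps the main open problem in the subject.\footnote{For divisor functions of all orders, Walsh \cite{Wa} has recently saved a power of the logarithm.}
\end{remark}

The spectral study of \eqref{Ddef} with $K=1$ began with Selberg \cite{Se}. Blomer and Harcos \cite{BH1} obtained an exact decomposition for arbitrary $\pi_{1,2}$ by realizing the weights in the Kirillov model. A twist of modulus $q$ moves the problem to level $q^2$, where the number of harmonics soon outweighs the saving $X^{1/2}$. The strongest result we know in this direction is due to Grimmelt and Merikoski \cite{GM}. It concerns the divisor function with any bounded twist of squarefree period $q$. For fixed $h$ it is nontrivial for $q\leq X^{0.438}$, and for $q\leq X^{1/2-\eps}$ under Selberg's eigenvalue conjecture.

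For the sum in Theorem~\ref{theorem2}, a power saving for $N\geq q^{3/4+\eps}$ is known for characters by work of Bykovskii \cite{By} and Blomer--Harcos \cite{BH2}, and for trace functions of prime modulus by work of Fouvry, Kowalski and Michel \cite{FKM}. The exponent $2/3$ was reached by Ghosh \cite{Gh} for characters of prime modulus, and by Lin and Michel \cite{LM} for trace functions whose modulus has two factors of suitable sizes. For characters modulo high prime powers, Ghosh and Mallesham \cite{GhM} obtained $13/20$.

We start, as in \cite{BH1}, from two bounded smooth vectors, but we do not decompose their product. We evaluate them at all Hecke neighbours of index $q$ of a point, in the spirit of \cite{FKM}. The twist then becomes a tensor product of contractions, one for each $q_i$. Jutila's variant of the circle method \cite{Ju} turns \eqref{Ddef} into an average of conjugates of this operator. We remove the tensor factors one by one with the $q$-analogue of van der Corput's method, due to Heath-Brown \cite{HB} and iterated by Graham and Ringrose \cite{GR}.\footnote{Van der Corput inequalities for vectors and operators are familiar in ergodic theory, see \cite{Be,NSZ}.} The new point is to difference the operators rather than their matrix entries. Products of contractions are contractions, so the cancellation supplied by Plancherel's identity survives every step. For $h\neq0$ only a scalar exponential sum in one variable remains.

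\section{Bounds for split twists}\label{section2}

In this section $K$ is $y$-split of modulus $q\leq X^{1-\eta}$, where $y:=X^{\eta/4}$, and $h$ may be zero. We may assume that $\|W_1\|=\|W_2\|=1$, that $|h|\leq X$, and that $X$ is large. Implied constants may depend on $\eps$, $\eta$, $\pi_1$, $\pi_2$. The symbol $\EE$ denotes a uniform average over a finite set, or over a period. We put
\[R:=X/q\geq X^\eta,\qquad C:=R^{11/20},\]
so that $y\leq R^{1/4}$.

\subsection{Kirillov model and Hecke neighbours}

Write
\[n(x):=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad \bar n(x):=\begin{pmatrix}1&0\\x&1\end{pmatrix},\quad a(u):=\begin{pmatrix}u&0\\0&1\end{pmatrix},\quad w:=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.\]
We need the following facts from \cite[Section~2]{BH1}. There is a smooth vector $\phi_1$ in $\pi_1$ such that
\begin{equation}\label{Fourier}
\phi_1(n(x)a(u))=\sum_{m\geq 1}\frac{\lambda_{\pi_1}(m)}{\sqrt m}W_1(mu)e(mx),\qquad x\in\RR,\quad u>0,
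\end{equation}
and likewise a smooth vector $\phi_2$ in $\pi_2$ attached to $\overline{W_2}$. The supremum of a smooth vector is controlled by its third Sobolev norm, and the fourth Sobolev norm of $\phi_j$ is $O(\|W_j\|)$. Hence the $\phi_j$ and their first Lie derivatives are bounded by a constant $M_0$ depending only on $\pi_{1,2}$.

Let $\Omega_q$ be the set of subgroups of index $q$ in the group $\ZZ^2$ of row vectors. It has $\sigma(q)=\sum_{d\mid q}d$ elements. Let $H_q$ be the space of functions on $\Omega_q$ with the inner product
\[\langle f_1,f_2\rangle:=\frac1q\sum_{\Lambda\in\Omega_q}f_1(\Lambda)\overline{f_2(\Lambda)}.\]
The formula $(\rho(\gamma)f)(\Lambda):=f(\Lambda\gamma)$ defines a unitary representation of $\SL_2(\ZZ)$ which factors through $\SL_2(\ZZ/q\ZZ)$. The bijection $\Lambda\mapsto(\Lambda+q_i\ZZ^2)_i$ identifies $H_q$ with $\bigotimes_iH_{q_i}$, compatibly with $\rho$.

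We identify $x\in\ZZ/q\ZZ$ with the subgroup spanned by $(1,x)$ and $(0,q)$. For $k\in\ZZ/q\ZZ$ let $e_k\in H_q$ be equal to $e(kx/q)$ at these points and to zero elsewhere. The $e_k$ are orthonormal. Define an operator $V$ on $H_q$ by
\[Ve_k:=K(k-h)\,e_{k-h},\]
and by $V=0$ on the orthogonal complement of the $e_k$. Put $Q_i:=q/q_i$, and let $\bar Q_i$ be its inverse modulo $q_i$. The Chinese remainder theorem gives $e_k=\bigotimes_ie_{k\bar Q_i}$, whence
\begin{equation}\label{tensor}
V=\bigotimes_iV_i,\qquad V_ie_k:=K_i(Q_ik-h)\,e_{k-h\bar Q_i},\qquad\|V_i\|\leq 1.
\end{equation}
Here $V_i$ acts on $H_{q_i}$ and is again extended by zero.

Let $M:=M_0(\sigma(q)/q)^{1/2}\ll X^\eps$, and define $\Phi_j:G\to H_q$ by
\[\Phi_j(g)(\Lambda):=M^{-1}\phi_j(b_\Lambda g),\]
where the rows of the matrix $b_\Lambda$ form a basis of $\Lambda$. By $\Gamma$-invariance the choice of basis is immaterial. For $\gamma\in\SL_2(\ZZ)$ and $Y$ in the Lie algebra of $G$ we have
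\begin{equation}\label{Phi}
\Phi_j(\gamma g)=\rho(\gamma)\Phi_j(g),\qquad\|\Phi_j(g)\|\leq 1,\qquad\|\Phi_j(g\exp Y)-\Phi_j(g)\|\ll\|Y\|.
\end{equation}

For $\xi\in\RR$ consider
\[I(\xi):=e(-h\xi/q)\,\bigl\langle V\Phi_1(n(\xi)a(1/R)),\Phi_2(n(\xi)a(1/R))\bigr\rangle.\]
Clearly $|I(\xi)|\leq 1$. In $G$ we have
\[\begin{pmatrix}1&x\\0&q\end{pmatrix}n(\xi)a(1/R)=n\left(\frac{x+\xi}q\right)a(1/X),\]
so \eqref{Fourier} yields
\[M^2I(\xi)=\sum_{m-n\equiv h\,(q)}\frac{\lambda_{\pi_1}(m)\lambda_{\pi_2}(n)}{\sqrt{mn}}K(n)W_1\left(\frac mX\right)W_2\left(\frac nX\right)e\left(\frac{m-n-h}q\,\xi\right).\]
Therefore $I$ has period $1$, and
\begin{equation}\label{integral}
D_h(K)=M^2\int_0^1I(\xi)\,d\xi.
\end{equation}

\subsection{Passing to rational points}

We now follow Jutila \cite{Ju}. Let $\cC$ be the set of primes in $[C/2,C]$ which do not divide $q$ and, if $h\neq0$, do not divide $h$. Only $O(1)$ primes are excluded, so $L:=\sum_{c\in\cC}(c-1)\asymp C^2/\log C$. On $\RR/\ZZ$ define
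\[\nu:=\frac R{2L}\sum_{c\in\cC}\ \sum_{a=1}^{c-1}\mathbf 1_{[a/c-1/R,\,a/c+1/R]}.\]
Its mean is $1$. Evaluating the Ramanujan sums, we see that for $k\neq0$ its $k$-th Fourier coefficient is
\[\frac{\sin(2\pi k/R)}{2\pi k/R}\cdot\frac1L\sum_{c\in\cC}\bigl(c\,\mathbf 1_{c\mid k}-1\bigr)\ll\frac{C\log(2|k|)}{L}\min\left(1,\frac R{|k|}\right).\]
Parseval gives $\|\nu-1\|_2\ll X^\eps R^{1/2}/C=X^\eps R^{-1/20}$. As $|I|\leq1$, we may insert $\nu$ into \eqref{integral} with an error of this size. It remains to average $I(a/c+u/R)$ over $a$, over $c\in\cC$, and over $|u|\leq 1$.

Fix $c$ and $u$. Given an integer $d$ not divisible by $c$, choose $a$ with $ad\equiv1\pmod c$ and $a\equiv0\pmod q$, and complete these entries to $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(\ZZ)$. Then
\[\gamma\equiv\gamma_d:=\begin{pmatrix}0&-\bar c\\c&d\end{pmatrix}\pmod q,\qquad e\left(-\frac{ha}{cq}\right)=\psi(d):=e\left(-\frac{h\,\overline{qd}}c\right),\]
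and a matrix multiplication shows that in $G$
\[n(a/c+u/R)\,a(1/R)=\gamma\,n(-d/c)\,a(R/c^2)\,w\,n(u).\]
For all $d\in\ZZ$ put
\[\alpha_j(d):=\Phi_j\bigl(n(-d/c)\,a(R/c^2)\,w\,n(u)\bigr),\qquad U_i(d):=\rho(\gamma_d)^*V_i\,\rho(\gamma_d).\]
We regard $U_i(d)$ as an operator on $H_q$ acting through the factor $H_{q_i}$. It is a contraction, and it has period $q_i$ in $d$. By \eqref{tensor} and \eqref{Phi},
\[I(a/c+u/R)=e\left(-\frac{hu}{qR}\right)\psi(d)\Bigl\langle\prod_iU_i(d)\,\alpha_1(d),\alpha_2(d)\Bigr\rangle.\]

The vectors $\alpha_j(d)$ have norm at most $1$ and period $cq$. They vary slowly: from $n(-1/c)a(R/c^2)=a(R/c^2)n(-c/R)$ and the boundedness of $wn(u)$ we infer
\begin{equation}\label{slow}
\|\alpha_j(d+1)-\alpha_j(d)\|\ll C/R=R^{-9/20}.
\end{equation}
When $d$ runs through the classes modulo $cq$ not divisible by $c$, the number $a$ covers the nonzero classes modulo $c$ evenly. We include the multiples of $c$, with $\psi(d):=1$, at the cost of $O(1/C)$. Altogether
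\begin{equation}\label{reduction}
D_h(K)\ll X^\eps\Bigl(R^{-1/20}+\sup_{|u|\leq1}\EE_{c\in\cC}|S(c,u)|\Bigr),
\end{equation}
where
\[S(c,u):=\EE_d\,\psi(d)\Bigl\langle\prod_iU_i(d)\,\alpha_1(d),\alpha_2(d)\Bigr\rangle.\]

\subsection{Differencing of operators}

Let $r,T\geq1$ be integers, and let $\mathbf t=(t_i^0,t_i^1)_{i=1}^r$ run through $\{1,\dots,T\}^{2r}$. For an operator-valued function $U$ on $\ZZ$ define
\[\partial_iU(d):=U(d+q_it_i^1)^*\,U(d+q_it_i^0).\]
Then $\partial_1\cdots\partial_rU(d)$ is a product of $2^r$ factors, one for each $\omega\in\{0,1\}^r$. The factor belonging to $\omega$ is $U(d+s_\omega)$ or its adjoint, where
\[s_\omega:=q_1t_1^{\omega_1}+\dots+q_rt_r^{\omega_r}.\]

\begin{lemma}\label{vdc}
Let $U_0,\dots,U_r$ be periodic functions on $\ZZ$ whose values are contractions on a Hilbert space $H$. Assume that $U_i$ has period $q_i\leq y$ for $i\geq1$, and that for $i\neq j$ the values of $U_i$ commute with the values of $U_j$ and their adjoints. Let $\alpha_1,\alpha_2:\ZZ\to H$ be periodic, with $\|\alpha_j(d)\|\leq1$ and $\|\alpha_j(d+1)-\alpha_j(d)\|\leq\Delta$. Put $A_{\mathbf t}:=\partial_1\cdots\partial_rU_0$. Then
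\[\bigl|\EE_d\langle U_0(d)\cdots U_r(d)\alpha_1(d),\alpha_2(d)\rangle\bigr|^{2^r}\ll_r\EE_{\mathbf t}\bigl|\EE_d\langle A_{\mathbf t}(d)\alpha_1(d),\alpha_1(d)\rangle\bigr|+\Delta Ty.\]
\end{lemma}

\begin{proof}
Denote the average on the left by $S$. Since $|S|\leq1$, we may assume $\Delta Ty\leq1$. Let $U:=U_0\cdots U_{r-1}$. We replace $d$ by $d+q_rt$ and average over $1\leq t\leq T$. This leaves $U_r(d)$ unchanged and moves $\alpha_j(d)$ by at most $\Delta Ty$, so
\[S=\EE_d\bigl\langle\EE_t\,U(d+q_rt)\alpha_1(d),\,U_r(d)^*\alpha_2(d)\bigr\rangle+O(\Delta Ty).\]
The second vector has norm at most $1$. By Cauchy--Schwarz,
\begin{align*}
|S|^2&\leq\EE_d\bigl\|\EE_t\,U(d+q_rt)\alpha_1(d)\bigr\|^2+O(\Delta Ty)\\
&=\EE_{t_r^0,t_r^1}\EE_d\langle\partial_rU(d)\alpha_1(d),\alpha_1(d)\rangle+O(\Delta Ty).
\end{align*}
This settles the case $r=1$. In general, the commutation hypothesis gives $\partial_rU=(\partial_rU_0)\cdots(\partial_rU_{r-1})$, and these factors satisfy the assumptions of the lemma with $r-1$ in place of $r$. We raise the last inequality to the power $2^{r-1}$ and conclude by H\"older's inequality and induction.
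\end{proof}

Before applying the lemma we always merge two factors of a split function if the product of their periods is at most $y$. When this process stops, at most one period is $\leq y^{1/2}$. Adding a trivial factor if there is none, we may therefore assume
\begin{equation}\label{rbound}
1\leq r\leq1+8/\eta.
\end{equation}

\section{Bounds for trace functions}

This section is needed only for Theorem~\ref{theorem3}. We identify $\Omega_p$ with $\FF_p\cup\{\infty\}$, so that $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ acts on the right by $x\mapsto(b+dx)/(a+cx)$. In particular, $\bar n(s)$ replaces $1/x$ by $1/x+s$. For $m\in\FF_p^\times$ the function
\[f_m(x):=e(m\bar x/p),\qquad f_m(\infty):=1,\qquad f_m(0):=0,\]
is an eigenvector of every $\rho(\bar n(s))$.

\begin{lemma}\label{words}
Let $\cK$ and $K_0$ be as in Theorem~\ref{theorem3}. Let $Z$ be the operator on $H_p$ with $Ze_k=K_0(k)e_k$ which annihilates the functions supported at $\infty$. There is a set $\cE\subset\FF_p^\times$ of at most $B^2$ elements, depending only on $\cK$, with the following property. Let $\ell\geq2$, let $z_1,\dots,z_\ell\in\FF_p$ be distinct, and let $Z_j$ be $\rho(\bar n(z_j))^*Z\rho(\bar n(z_j))$ or its adjoint. Then
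\[\langle Z_\ell\cdots Z_1f_m,f_m\rangle\ll_{B,\ell}p^{-1/2},\qquad m\in\FF_p^\times\setminus\cE.\]
\end{lemma}

\begin{proof}
We shall see that the first operator creates a singularity which the later ones can move but not remove. We may assume that $p$ is odd. Write $f\approx f'$ if $\|f-f'\|\ll p^{-1/2}$ in $H_p$. Bounded operators respect this relation, and it allows us to alter a bounded function at $O(1)$ points. Put $\hat f(n):=p^{-1/2}\sum_{x\in\FF_p}f(x)e(-nx/p)$, so that $\widehat{Zf}=K_0\hat f$. The dual $\cK^\vee$ satisfies the same hypotheses as $\cK$, and everything we say about $Z$ also applies to $Z^*$.

Call a middle extension sheaf on $\mathbb A^1_{\FF_p}$ \emph{simple} if it is geometrically irreducible, pure of weight $0$, and of conductor $O_{B,\ell}(1)$. Let $\cL_x$ be the Artin--Schreier sheaf with trace function $n\mapsto e(xn/p)$. We use the following standard facts, see \cite{De}, \cite{La}, \cite[Sections~7.3--7.4]{Ka2} and \cite[Sections~8--9]{FKM}.
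\begin{enumerate}
\item[(a)] The trace functions of two geometrically non-isomorphic simple sheaves have inner product $O(p^{-1/2})$.
\item[(b)] The product of the trace functions of two simple sheaves is $\approx$ a linear combination, with $O(1)$ terms and bounded coefficients, of trace functions of simple sheaves which are geometric summands of the tensor product on a dense open set.
\item[(c)] Let $\cF$ be simple and not geometrically isomorphic to any $\cL_x$. The inverse Fourier transform of its trace function is, up to sign, the trace function of a sheaf $\cG$ of the same kind, and $\cG$ is ramified at $x\in\mathbb A^1$ if and only if $\cF\otimes\cL_x$ has a slope less than $1$ at $\infty$. The symmetric statement holds for the Fourier transform.
\item[(d)] If in (c) the sheaf $\cG$ is unramified at $\infty$, then $\cF$ is lisse on $\mathbb G_m$, and the inertia group $I_0$ at $0$ acts trivially on the quotient of the generic fibre of $\cF$ by its $I_0$-invariants.
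\end{enumerate}
For $x\in\FF_p^\times$, call a function \emph{marked at $x$} if it is $\sqrt p$ times the indicator of $x$, or the trace function of a simple sheaf ramified at $x$. By (c), up to constants of modulus $1$, the Fourier transforms of these functions are exactly the trace functions of the simple sheaves $\cF$ for which $\cF\otimes\cL_x$ has a slope less than $1$ at $\infty$.

\emph{Step 1: outside an exceptional set of $m$, the function $Zf_m$ is $\approx$ the trace function of a simple sheaf ramified at $\infty$, up to sign.} We have $\hat f_m(n)=\Kl_2(-mn;p)$. Let $\cM_m$ be the corresponding Kloosterman sheaf. By \cite{Ka1} it is lisse on $\mathbb G_m$, its geometric monodromy group is $\SL_2$, and $I_0$ acts on it nontrivially and unipotently. The sheaves $\Sym^2\cM_m$ are geometrically irreducible, and they are pairwise non-isomorphic because their wild part at $\infty$ has the phases $\pm4\sqrt{-mn}$. Let $\cE$ be the set of $m$ for which $\Sym^2\cM_m$ occurs geometrically in $\End(\cK)\cong\End(\cK^\vee)$. Then $|\cE|\leq B^2$.

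Let $m\notin\cE$. Since $\End(\cM_m)=1\oplus\Sym^2\cM_m$, Schur's lemma shows that the middle extension $\cF$ of $\cK\otimes\cM_m$ is simple. Its rank is at least $2$, so (c) provides a sheaf $\cG$ whose trace function is $\approx\pm Zf_m$. Suppose that $\cG$ is unramified at $\infty$. By (d), $\cK$ is lisse on $\mathbb G_m$, and $(\tau-1)^2=0$ on $\cF$ for all $\tau\in I_0$. Let $\tau$ act on $\cK$ and $\cM_m$ by $1+N_1$ and $1+N_2$. Then $N_2^2=0$, and also $N_1^2=0$ because $\cK$ embeds into $\cF$ as a representation of $I_0$. Thus
\[0=(\tau-1)^2=2N_1\otimes N_2.\]
So $I_0$ is the union of the kernels of its actions on $\cK$ and on $\cM_m$. The second kernel is a proper subgroup, hence the first is all of $I_0$, and $\cK$ is lisse on $\mathbb A^1$. Its Euler characteristic $\operatorname{rank}\cK-\operatorname{Swan}_\infty\cK$ is positive by the hypothesis on the slopes. This is impossible, as $H^0_c$ and $H^2_c$ vanish for a geometrically irreducible nontrivial lisse sheaf on $\mathbb A^1$.

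\emph{Step 2: if $f$ is marked at $x$, then $Zf$ is $\approx$ a bounded linear combination of $O(1)$ functions marked at $x$.} Let $\cF$ be the sheaf of $\hat f$, and let $\cF'$ be one of the summands of $\cK\otimes\cF$ given by (b). Generically, $\cF$ is a geometric quotient of $\cK^\vee\otimes\cF'$. Suppose that all slopes of $\cF'\otimes\cL_x$ at $\infty$ are at least $1$. Tensoring with $\cK^\vee$, whose slopes are less than $1$, preserves this property. It then holds for $\cF\otimes\cL_x$ too, a contradiction. Hence the inverse Fourier transform of the trace function of $\cF'$ is a unimodular multiple of a function marked at $x$.

\emph{Step 3.} Up to a factor of modulus $1$, the inner product in the lemma is
\[\bigl\langle Z'\rho(\bar n(z_\ell-z_{\ell-1}))\,Z'\cdots Z'\rho(\bar n(z_2-z_1))\,Z'f_m,\ f_m\bigr\rangle,\]
where each $Z'$ is $Z$ or $Z^*$. The operator $\rho(\bar n(t))$ moves a singularity or a point mass from $-1/s$ to $-1/(s+t)$, where $s=0$ corresponds to $\infty$. By Steps~1 and 2 and induction on $j\geq2$, the vector obtained after the $j$-th operator $Z'$ is $\approx$ a bounded linear combination of $O(1)$ functions marked at $-1/(z_j-z_1)$. This point lies in $\FF_p^\times$ because the $z_j$ are distinct. Finally, $f_m$ is bounded and its sheaf is lisse on $\mathbb G_m$, so by (a) its inner product with any marked function is $O(p^{-1/2})$.
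\end{proof}

\section{Proof of Theorem~1}

We keep the notation of Section~\ref{section2} and assume \eqref{rbound}. We apply Lemma~\ref{vdc} to $S(c,u)$ with the scalar function $U_0:=\psi$ and with $T:=\lfloor R^{1/10}\rfloor$. By \eqref{slow} we have $\Delta Ty\ll R^{-1/10}$, hence
\begin{equation}\label{scalar}
|S(c,u)|^{2^r}\ll\EE_{\mathbf t}\Bigl|\EE_d\,A_{\mathbf t}(d)\,\|\alpha_1(d)\|^2\Bigr|+R^{-1/10}.
\end{equation}
The tuples with $t_i^0=t_i^1$ for some $i$ contribute $O(1/T)$. Consider any other tuple. Outside $O(1)$ classes modulo $c$ we have $A_{\mathbf t}(d)=e(F(d)/c)$, where
\[F(x):=-h\bar q\sum_{\omega\in\{0,1\}^r}\frac{(-1)^{\omega_1+\dots+\omega_r}}{x+s_\omega}\in\FF_c(x).\]
The integers $s_\omega$ lie in $[1,rTy]\subset[1,c)$, and their maximum is attained by exactly one $\omega$. Since $c\nmid h$, the function $F$ has a simple pole in $\FF_c$. So $F(x)+kx$ is nonconstant of bounded degree for every $k$, and its complete exponential sum is $O(c^{1/2})$ by Weil's bound \cite{We}. With $J:=\lfloor R^{7/20}\rfloor<c$, completion gives
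\[\EE_{1\leq j\leq J}\,A_{\mathbf t}(d+j)\ll J^{-1}C^{1/2}\log C\ll R^{-1/20},\qquad d\in\ZZ.\]
In \eqref{scalar} we replace $d$ by $d+j$ and average over $j$. By \eqref{slow} this changes $\|\alpha_1(d)\|^2$ by $O(R^{-1/10})$. We conclude that $|S(c,u)|^{2^r}\ll R^{-1/20}$, and \eqref{reduction} becomes
\[D_h(K)\ll X^\eps R^{-2^{-r}/20}.\]
In view of $R\geq X^\eta$ and \eqref{rbound}, the theorem follows.

\section{Proof of Theorem~2}

Let $\delta_1$ be the exponent that Theorem~\ref{theorem1} attaches to $\eta/4$, and put $\kappa:=\min(\eta/10,\delta_1/40)$. Write $K=K'K''$, where $K'$ is a maximal subproduct of $K$ with modulus $q'\leq N^{1-\eta/2}$. By maximality the period $q'':=q/q'$ of $K''$ satisfies $q''\leq N^{1-9\eta/20}$.

We use the Rankin--Selberg bound $\sum_{n\leq x}\lambda_\pi(n)^2\ll x$. It shows that the terms $n\leq2N^{1-\kappa}$ contribute $O(N^{1-\kappa})$, so it suffices to treat a block $X<n\leq2X$ with $N^{1-\kappa}\leq X\leq N$. Choose a weight $W$ with $|W|\leq2$ and $\|W\|\ll N^{8\kappa}$ such that $W(x)=\sqrt x$ on $[1+N^{-\kappa},2-N^{-\kappa}]$, and put
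\[b(n):=\frac{\lambda_\pi(n)}{\sqrt n}\,K'(n)\,e(\beta n)\,W\left(\frac nX\right),\qquad\Sigma:=\sum_nK''(n)\,b(n).\]
By Cauchy--Schwarz the block equals $X^{1/2}\Sigma+O(XN^{-\kappa/2})$.

Let $T:=\lfloor N^\kappa\rfloor$, so that $q''T\leq X$. By periodicity,
\[\Sigma=\sum_nK''(n)\,\EE_{1\leq t\leq T}\,b(n+q''t),\]
and only $O(X)$ values of $n$ contribute. Therefore
\[|\Sigma|^2\ll X\,\EE_{t,t'}\Bigl|\sum_nb\bigl(n+q''(t-t')\bigr)\overline{b(n)}\Bigr|.\]
For $t=t'$ the inner sum is $O(1)$. Otherwise $h:=q''(t-t')$ is nonzero, and the inner sum is $e(\beta h)$ times the sum \eqref{Ddef} with weights $W$, $\overline W$ and twist $K'(n+h)\overline{K'(n)}$. This twist is split with the same periods as $K'$. Since
\[N^{\eta/20}\leq X^{\eta/16},\qquad q'\leq X^{1-\eta/4},\]
Theorem~\ref{theorem1} bounds the inner sum by $O(N^{16\kappa}X^{-\delta_1})=O(N^{-\kappa})$. Hence $\Sigma\ll X^{1/2}N^{-\kappa/2}$. Summing over the dyadic blocks, we obtain the theorem with $\delta=\kappa/2$.

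\section{Proof of Theorem~3}

Implied constants may now also depend on $B$. We apply Section~\ref{section2} with $h=0$ to the split function $B^{-1}K_0K'$, so that $\psi=1$. The factor $B^{-1}K_0$ gets the index $0$, with $q_0:=p$, and the factors of $K'$ are arranged to satisfy \eqref{rbound}. Thus $BV_0$ is the operator $Z$ of Lemma~\ref{words} for the function $k\mapsto K_0(q'k)$, whose sheaf satisfies the same hypotheses as $\cK$. Let $\cE$ be its exceptional set. With $T:=\lfloor R^{1/10}\rfloor$, Lemma~\ref{vdc} gives
\begin{equation}\label{operator}
|S(c,u)|^{2^r}\ll\EE_{\mathbf t}\bigl|\EE_d\langle A_{\mathbf t}(d)\alpha_1(d),\alpha_1(d)\rangle\bigr|+R^{-1/10},
\end{equation}
where $A_{\mathbf t}(d)$ is a contraction acting through $H_p$.

As $\gamma_{d+1}=\gamma_d\,n(\bar c)$, the shift $d\mapsto d+1$ conjugates $A_{\mathbf t}(d)$ by $\rho(n(\bar c))$. The eigenspaces of this operator on $H_p$ are the lines $\CC e_k$ for $k\in\FF_p^\times$, and the plane spanned by the constant function and the indicator of $\infty$. Let $P_k$ and $P_0$ be the orthogonal projections onto them, extended to $H_q$. Then
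\[\EE_{0\leq j<p}\,A_{\mathbf t}(d+j)=\sum_{k\in\FF_p}P_kA_{\mathbf t}(d)P_k.\]
Using \eqref{slow} and $p\leq R^{1/4}$ we deduce
\begin{equation}\label{blocks}
\bigl|\EE_d\langle A_{\mathbf t}(d)\alpha_1(d),\alpha_1(d)\rangle\bigr|\leq\EE_d\sum_{k\in\FF_p}\|P_kA_{\mathbf t}(d)P_k\|\,\|P_k\alpha_1(d)\|^2+O(R^{-1/5}).
\end{equation}

Since $p\nmid q'$, the $s_\omega$ are distinct modulo $p$ for all but a proportion $O(1/p+1/T)$ of the tuples $\mathbf t$. We have $\gamma_d=\bar n(-cd)\gamma_0$, and $\rho(\gamma_0)e_k=f_{-k\bar c^2}$ for $k\neq0$. For the good tuples, Lemma~\ref{words} with the points $-c(d+s_\omega)$ therefore shows that $\|P_kA_{\mathbf t}(d)P_k\|\ll p^{-1/2}$, unless $k=0$ or $k=-mc^2$ with $m\in\cE$. Now \eqref{operator} and \eqref{blocks} yield
\begin{equation}\label{exceptional}
|S(c,u)|^{2^r}\ll p^{-2/5}+\EE_d\|P_0\alpha_1(d)\|^2+\sum_{m\in\cE}\EE_d\|P_{-mc^2}\alpha_1(d)\|^2.
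\end{equation}

We turn to the term with $P_0$. The subgroups $\Lambda\in\Omega_q$ with $p$-component $\infty$ make up a proportion $1/(p+1)$, so they contribute at most $1/(p+1)$ to $\|\Phi_1(g)\|^2$. Projecting onto the constants in $H_p$ means averaging $\phi_1(b_\Lambda g)$ over the subgroups $\Lambda$ of index $p$ in a fixed $\Lambda'\in\Omega_{q'}$. This average is $\lambda_{\pi_1}(p)\sqrt p\,(p+1)^{-1}\phi_1(b_{\Lambda'}g)$, because $\phi_1$ is a Hecke eigenfunction. The angle between the two vectors spanning our plane is bounded away from zero, and $|\lambda_{\pi_1}(p)|\leq2p^{7/64}$ by \cite[Appendix~2]{KS}. Hence
\[\|P_0\alpha_1(d)\|^2\ll\frac{1+\lambda_{\pi_1}(p)^2}p\ll p^{-1/2}.\]

The remaining terms in \eqref{exceptional} are small on average over $c$. For real $v\in[C/2,C]$ put
\[\mu_k(v):=\int_0^1\bigl\|P_k\Phi_1\bigl(n(x)a(R/v^2)w\,n(u)\bigr)\bigr\|^2dx.\]
The integrand has period $1$, since $P_k$ commutes with $\rho(n(1))$. From \eqref{Phi} we get
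\[\sum_k\mu_k(v)\leq1,\qquad\mu_k(v')-\mu_k(v)\ll\frac{|v'-v|}C,\qquad\EE_d\|P_k\alpha_1(d)\|^2=\mu_k(c)+O(R^{-9/20}).\]
Among $p$ consecutive integers $c$, the expression $-mc^2$ takes each value modulo $p$ at most twice. The sum of $\mu_{-mc^2}(c)$ over such a block is thus at most $2+O(p^2/C)\ll1$. By positivity,
\[\EE_{c\in\cC}\,\mu_{-mc^2}(c)\ll\frac{\log C}C\sum_{C/2\leq c\leq C}\mu_{-mc^2}(c)\ll\frac{\log C}p.\]
We conclude from \eqref{exceptional} that $\EE_{c\in\cC}|S(c,u)|^{2^r}\ll X^\eps p^{-2/5}$. H\"older's inequality and \eqref{reduction} now give
\[D_0(K_0K')\ll X^\eps p^{-2^{-r}/5},\]
which proves the theorem by \eqref{rbound}.

\end{document}
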